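\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}\ }

\begin{document}

\title[Weyl's law for GMC in arbitrary dimension]{Weyl's law for Gaussian multiplicative chaos on manifolds of arbitrary dimension}
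\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu_\gamma$ be a subcritical Gaussian multiplicative chaos on a closed Riemannian manifold $M$ of dimension $d\ge1$. We find the almost sure asymptotics of the eigenvalues of $(-\Delta)^{s/2}f=\lambda f\mu_\gamma$. If $s>\gamma\sqrt{2d}-\gamma^2/2$, the number of eigenvalues below $\lambda$ is $\mathbf c\,\mu_{\theta\gamma}(M)\lambda^\theta$ with a power-saving error, where $\theta$ solves a KPZ equation and $\mathbf c$ does not depend on $M$. Below this threshold the counting function is infinite. Unless $s=d$, the leading coefficient is the mass of a second chaos, singular with respect to the first, which also gives the average distribution of the eigenfunctions. For $d=s=2$ we recover the constant of Berestycki and Wong. The proof combines a finite-range decomposition of both the field and the Green function with Schatten class estimates and a renewal equation.
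\end{abstract}

\subjclass[2020]{Primary 60G57, 35P20; Secondary 58J50, 47B10}
\keywords{Gaussian multiplicative chaos; Weyl's law; Liouville Brownian motion; KPZ relation; Schatten classes}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Gaussian multiplicative chaos (GMC), introduced by Kahane \cite{Kah85}, is the renormalized exponential of a log-correlated Gaussian field. It models intermittency in turbulence and is the volume form of Liouville quantum gravity \cite{RV14,BP25}. Its harmonic analysis was initiated by Garban and Vargas \cite{GV23}, and the size of its individual Fourier coefficients is now well understood. The Fourier dimension is
\[
D_{\gamma,d}=\begin{cases}d-\gamma^2,&0<\gamma<\sqrt{d/2},\\ (\sqrt{2d}-\gamma)^2,&\sqrt{d/2}\le\gamma<\sqrt{2d}.\end{cases}
\]
This was shown by Lin, Qiu and Tan \cite{LQT24,LQT25} for $d\le2$, by Chen, Lin and Qiu \cite{CLQ25} for a particular field on each torus $\T^d$, and by Orsoni and Verreault \cite{OV26} for all smooth log-correlated covariances on $\T^d$. For the critical chaos see \cite{CCFG26,Won26}. Chen, Lin and Qiu also proposed to carry the theory to compact manifolds by means of the Laplace--Beltrami operator.

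The Fourier coefficients of a measure $\mu$ are the entries of a matrix, that of the form $\int|f|^2\dd\mu$ on a Sobolev space. On a manifold the entries depend on a choice of eigenbasis, but the spectrum of the matrix is intrinsic. It is described by the problem
\begin{equation}\label{eq:problem}
(-\Delta)^{s/2}f=\lambda f\mu .
\end{equation}
When $\mu$ is a GMC and $s=2$, this is the eigenvalue problem of Liouville Brownian motion. We prove Weyl's law for \eqref{eq:problem}, and find the following principle.
\begin{center}
\emph{The Weyl coefficient of a chaos is the total mass of another chaos.}
\end{center}

The closest earlier result is that of Berestycki and Wong \cite{BW23}. For the Gaussian free field in a planar domain and $s=2$, they proved that the counting function divided by $\lambda$ converges in probability to an explicit multiple of the Liouville area. See \cite{Ber25} for a survey, \cite{BK26} for the heat trace and \cite{Won26} for the critical surface. For $d>2$, Bertacco and Gwynne \cite{BG25} computed the pointwise spectral dimension of Liouville Brownian motion, which depends on the thickness of the starting point.

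For general singular measures, estimates for the counting function go back to Birman and Solomyak \cite{BS80}; see also \cite{NS95}. When $s=2$ its growth exponent is governed by the $L^q$-spectrum of the measure \cite{KN22}, so in that case our exponent can be anticipated from the multifractal analysis of GMC \cite{Bert23}. Exact asymptotics require more structure, as with self-similar measures on the line \cite{SV95} or measures on Lipschitz surfaces \cite{RT22}. To our knowledge, none were available for GMC outside the case $d=s=2$.

Two difficulties appear outside that case. When $s\ne d$, most eigenvalues are produced near points that the measure does not charge. Moreover, for general $s$ there is neither a Markov process nor Dirichlet--Neumann bracketing. We work instead with the Green operator, and decompose it into smooth pieces of finite range in the way that \cite{CLQ25} decomposes the field.

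\subsection{Main results}

Let $M$ be a smooth closed connected Riemannian manifold of dimension $d\ge1$. Let $(\varphi_j)_{j\ge0}$ be a real orthonormal basis with $-\Delta\varphi_j=\omega_j^2\varphi_j$ and $0=\omega_0<\omega_1\le\cdots$. Write $\sigma_d$ for the area of the unit sphere in $\R^d$. The log-correlated field on $M$ is
\[
X=\Big(\frac{(2\pi)^d}{\sigma_d}\Big)^{1/2}\sum_{j\ge1}\omega_j^{-d/2}\xi_j\varphi_j,
\]
where the $\xi_j$ are independent standard Gaussians. For $d=2$ it is the Gaussian free field. Its covariance is $-\log\dist(x,y)+g(x,y)$ with $g$ continuous. For $0<\beta<\sqrt{2d}$ put
\[
\mu_\beta(\mathrm dx)=e^{\beta^2g(x,x)/2}\,\mathrm{GMC}^\beta(\mathrm dx),
\]
where $\mathrm{GMC}^\beta$ is the usual chaos $e^{\beta X-\beta^2\E[X^2]/2}\,\vol$. On a flat torus the prefactor is constant.

For $s>0$ and a finite measure $\mu$, let $N(\lambda;\mu)$ be the supremum of the dimensions of the subspaces of $C^\infty(M)$ on which
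\[
\|(-\Delta)^{s/4}f\|_{L^2(\vol)}^2<\lambda\int_M|f|^2\dd\mu\qquad\text{for } f\ne0 .
\]
If $H^{s/2}(M)$ maps compactly into $L^2(\mu)$, this is the number of eigenvalues of \eqref{eq:problem} below $\lambda$. Define
\begin{equation}\label{eq:tau}
\tau(p)=d-\Big(s+\frac{\gamma^2}2\Big)p+\frac{\gamma^2}2p^2,\qquad s_\gamma=\gamma\sqrt{2d}-\frac{\gamma^2}{2}.
\end{equation}
For $s>s_\gamma$ the polynomial $\tau$ has two distinct positive zeros, with product $2d/\gamma^2$. We denote the smaller one by $\theta$. Thus $\theta\gamma<\sqrt{2d}$, and $\theta=1$ exactly when $s=d$.

\begin{theorem}\label{thm:main}
Let $d\ge1$, $0<\gamma<\sqrt{2d}$ and $s>0$.
\begin{enumerate}
\item If $s>s_\gamma$, there are $\mathbf c=\mathbf c(d,s,\gamma)\in(0,\infty)$, independent of $M$, and $\delta>0$ such that almost surely
\[
N(\lambda;\mu_\gamma)=\mathbf c\,\mu_{\theta\gamma}(M)\,\lambda^\theta+O(\lambda^{\theta-\delta})\qquad\text{as }\lambda\to\infty .
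\]
Moreover, almost surely, for all $V\in C(M)$ simultaneously,
\begin{equation}\label{eq:weighted}
\lim_{\lambda\to\infty}\lambda^{-\theta}N(\lambda;e^V\mu_\gamma)=\mathbf c\int_Me^{\theta V}\dd\mu_{\theta\gamma}.
\end{equation}
\item If $s<s_\gamma$, then almost surely $N(\lambda;\mu_\gamma)=\infty$ for every $\lambda>0$.
\end{enumerate}
\end{theorem}

We do not treat the borderline case $s=s_\gamma$. In general $\mathbf c$ is given by a renewal integral, which we evaluate on two curves of parameters.

\begin{theorem}\label{thm:const}
If $s=d$, so that $\theta=1$, then
\[
\mathbf c=\frac{\sigma_d}{(2\pi)^d\,(d-\gamma^2/2)}.
\]
If $\gamma<\sqrt{d/2}$ and $s=(d+\gamma^2)/2$, so that $\theta=2$, then
\[
\mathbf c=\frac{\sigma_dR_{d,s}^2}{d-2\gamma^2},\qquad\text{where } R_{d,s}=\frac{\Gamma((d-s)/2)}{2^s\pi^{d/2}\Gamma(s/2)}.
\]
\end{theorem}

\begin{corollary}\label{cor:eigenfunctions}
Let $s>s_\gamma$. Let $(f_n)_{n\ge0}$ be the eigenfunctions of \eqref{eq:problem} for $\mu=\mu_\gamma$, orthonormal in $L^2(\mu_\gamma)$, with eigenvalues $0=\lambda_0<\lambda_1\le\cdots$. Then almost surely
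\[
\frac1{N(\lambda;\mu_\gamma)}\sum_{\lambda_n<\lambda}|f_n|^2\mu_\gamma\longrightarrow\frac{\mu_{\theta\gamma}}{\mu_{\theta\gamma}(M)}\qquad\text{weakly as }\lambda\to\infty.
\]
\end{corollary}

Since $\mu_\beta$ is carried by the $\beta$-thick points of $X$, this limit is singular with respect to $\mu_\gamma$ whenever $s\ne d$.

\begin{remark*}
For Liouville Brownian motion ($s=2$) in dimension $d\ge3$, the condition $s>s_\gamma$ reads $\gamma<\sqrt{2d}-\sqrt{2d-4}$, and $\theta$ exceeds the classical exponent $d/2$. For example, on every closed three-manifold,
\[
N(\lambda;\mu_1)\sim\frac{\mu_2(M)}{4\pi}\,\lambda^2\qquad\text{almost surely.}
\]
For $d=s=2$, replacing $-\Delta$ by $-\Delta/2$ turns $\mathbf c$ into the constant $1/(\pi(2-\gamma^2/2))$ of \cite{BW23}. The case $d=s=1$ is the Steklov problem for a disc with Liouville boundary length.
\end{remark*}

\begin{remark*}
On $\T^d=\R^d/\Z^d$, the function $N(\lambda;\mu)$ counts, up to an error of one, the eigenvalues above $1/\lambda$ of the matrix
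\[
\big(|2\pi\boldsymbol n|^{-s/2}\,\widehat\mu(\boldsymbol n-\boldsymbol m)\,|2\pi\boldsymbol m|^{-s/2}\big)_{\boldsymbol n,\boldsymbol m\ne0}.
\]
The Fourier dimension shows that this matrix is Hilbert--Schmidt for $s>d-D_{\gamma,d}/2$. Theorem~\ref{thm:main} shows that, for $s>s_\gamma$, it lies in the Schatten class $\mathcal S_p$ if and only if $p>\theta$. The two branches of the curve $s=d-D_{\gamma,d}/2$ are the curves $\theta=2$ and $s=s_\gamma$.

In \eqref{eq:weighted} the function $V$ may depend on $X$. The leading term is therefore determined for every field that can be coupled with $X$ so that the difference is continuous.
\end{remark*}

\subsection{Outline of the proof}

The following heuristic explains $\theta$. A bump function on a ball $B$ of radius $e^{-j}$ has inverse Rayleigh quotient of order $w=e^{(d-s)j}\mu_\gamma(B)$. Summing over a covering by such balls gives $\E[\sum w^p]\approx e^{\tau(p)j}$. All scales contribute equally when $p=\theta$, and $\sum w^\theta$ is then an approximation of the chaos with parameter $\theta\gamma$.

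\subsubsection{Decoupling in Schatten classes}
The Green operator lies in $\mathcal S_p$ for $p>\theta$. Its part that couples a convex cell to the complement involves only a fraction $e^{-j}$ of the balls of radius $e^{-j}$, and so lies in $\mathcal S_q$ for some $q<\theta$. This gap lets us cut $M$ into a small power of $\lambda$ many cells. On each cell we freeze the coarse field and flatten the metric. The use of a better Schatten class to discard couplings follows Birman and Solomyak \cite{BS80}.

\subsubsection{Renewal equation and law of large numbers}
In $\R^d$, decoupling and scaling show that the mean counting function solves a renewal equation with Gaussian steps, up to a power-saving error. This turns crude upper and lower bounds into exact asymptotics. A conditional law of large numbers over the cells then produces $\mu_{\theta\gamma}$. Renewal arguments for spectra are due to \cite{KL93,SV95}, and to Hambly \cite{Ham00} for random recursive fractals. The splitting into conditionally independent families is the one used in \cite{LQT24,CLQ25,OV26}.

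\subsection{Organization of the paper}

We collect notation and standard tools in \S\ref{sec:prelim} and construct the decomposition in \S\ref{sec:decomp}. Theorem~\ref{thm:main}(1) is proved in \S\ref{sec:weyl}, and the remaining statements in \S\ref{sec:rest}.

\section{Notations and preliminaries}\label{sec:prelim}

\subsection{Notations}

Positive constants $c,C$, and those implicit in $\lesssim$ and $O(\cdot)$, may depend on $M$, $s$, $\gamma$ and on fixed exponents and functions. They do not depend on scales, cells or spectral parameters. The notation $A\lessgtr B(\pm)$ stands for $B(-)\le A\le B(+)$.

For a compact operator $T$ and $p>0$, let $\|T\|_p$ be its Schatten (quasi-)norm. If $T$ is self-adjoint, $n(u;T)$ is the number of its eigenvalues larger than $e^{-u}$.

We work on $M$ and on $\R^d$ in parallel. On $\R^d$, all estimates concern sets contained in a fixed large ball. On $M$ we fix a smooth triangulation, each simplex being a Euclidean simplex in a chart defined on a neighbourhood of it. A \emph{cell} is a convex Borel subset of one of these simplices, or of $\R^d$. Partitions into cells are understood up to sets of zero volume. A \emph{normalized chart at $x_0$} is the chart of a simplex containing $x_0$, followed by an affine map, such that $x_0$ is the origin and the metric there is the identity.

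For $j\ge0$ fix a maximal $e^{-j}$-separated set $\mathcal N_j$ and a Borel partition into sets $I_z\subset B(z,e^{-j})$, $z\in\mathcal N_j$. Then $\#\mathcal N_j\lesssim e^{dj}$. Uniformly over cells, only $O(e^{(d-1)j})$ points of $\mathcal N_j$ lie within distance $2e^{-j}$ of the boundary of a cell.

A smooth kernel $H(x,y)$ has \emph{size $h$ at scale $j$} on a set if, in the fixed charts, $|\partial^{\boldsymbol\alpha}H|\le C_{\boldsymbol\alpha}he^{|\boldsymbol\alpha|j}$ on that set for every multi-index $\boldsymbol\alpha$.

\subsection{Key technical tools}

\subsubsection{Singular values}
We use standard facts from \cite[Chapters~9 and~11]{BS87}. The triangle inequality for $\|\cdot\|_p^{\min(p,1)}$ gives
\begin{equation}\label{eq:triangle}
\Big\|\sum_{j\ge0}T_j\Big\|_p^p\lesssim\sum_{j\ge0}(1+j)^{2p}\|T_j\|_p^p,\qquad
\Big\|\sum_{i=1}^LT_i\Big\|_p^p\le L^p\sum_{i=1}^L\|T_i\|_p^p .
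\end{equation}
For self-adjoint $T,E$ and $0<\eta\le1$, Weyl's inequalities give
\begin{equation}\label{eq:weylineq}
n(u;T+E)\lessgtr n(u\pm\eta;T)\pm(2e^u/\eta)^p\|E\|_p^p .
\end{equation}
The last term can be omitted if $\|E\|\le\eta e^{-u}/2$.

\subsubsection{Gaussian suprema}
Let $Z$ be a smooth centered Gaussian field on $M$ or on a cell, with $\E[Z^2]\le\varsigma^2$ and $\E[|\nabla Z|^2]\le\varsigma^2e^{2t}$. Dudley's bound and the Borell--TIS inequality \cite{AT07} give
\begin{equation}\label{eq:gauss}
\PP\big(\sup|Z|>\varsigma(C\sqrt{1+t}+y)\big)\le2e^{-y^2/2},\qquad y\ge0 .
\end{equation}

\subsubsection{Sums of independent variables}
Let $1<\alpha\le2$, and suppose that the centered variables $Z_i$ can be divided into $L$ families, each consisting of independent variables. The von Bahr--Esseen inequality \cite{vBE65} gives
\begin{equation}\label{eq:vbe}
\E\Big[\Big|\sum_iZ_i\Big|^\alpha\Big]\le2L^{\alpha-1}\sum_i\E[|Z_i|^\alpha].
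\end{equation}

\section{Smooth decomposition of the field and of the Green function}\label{sec:decomp}

Fix a radial $\chi\in C_c^\infty(B(0,1/2))$ with $\chi\ge0$ and $\int_{\R^d}\chi^2=1$. Put $k=\chi*\chi$ and write $\int\chi(x)e^{-ix\cdot\xi}\dd x=F(|\xi|)$. Then $F$ is a real even Schwartz function, $F(0)>0$, and its Fourier transform is supported in $[-1/2,1/2]$. Define $a_s$, $K$ and $g_0$ by
\[
a_s=\int_0^\infty\rho^{s-1}F(\rho)^2\dd\rho,\qquad
K(x)=\int_0^\infty k(e^vx)\dd v=\log\frac1{|x|}+g_0+o(1)\quad(x\to0).
\]
Plancherel's formula gives $a_d=(2\pi)^d/\sigma_d$.

For $v\ge0$, let $\chi_v$ and $k_v$ be the integral kernels of $e^{-dv}F(e^{-v}\sqrt{-\Delta})$ and $e^{-dv}F(e^{-v}\sqrt{-\Delta})^2$. On $\R^d$ they are $\chi(e^v(x-y))$ and $k(e^v(x-y))$. This way of obtaining finite range from the wave equation is due to Bauerschmidt \cite{Bau13}. Let $W$ be a white noise on $\R\times M$, or on $\R\times\R^d$, and let $\F_t$ be generated by its restriction to times in $(0,t]$. The field
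\[
X_t(x)=\int_0^t\!\!\int e^{dv/2}\chi_v(x,y)\,W(\mathrm dv,\mathrm dy)
\]
has covariance $\int_0^tk_v\dd v$. For $0<\beta<\sqrt{2d}$ set
\[
\nu_\beta^{(r)}=\lim_{t\to\infty}e^{\beta(X_t-X_r)-\beta^2(t-r)/2}\,\vol,\qquad\nu_\beta=\nu^{(0)}_\beta,\qquad\nu_{\beta,t}=\E[\nu_\beta\,|\,\F_t].
\]

\begin{proposition}\label{prop:decomp}
On $M$ the following properties hold.
\begin{enumerate}
\item[(P0)] (Smoothness). The kernels $\chi_v$ and $k_v$ have size $1$ at scale $v$.
\item[(P1)] (Finite range). They vanish for $\dist(x,y)>e^{-v}/2$ and $\dist(x,y)>e^{-v}$, respectively.
\item[(P2)] (Local flatness). If $e^{-v}\le\rho\le c$, then in a normalized chart at $x_0$ the kernels $\chi_v(x,y)-\chi(e^v(x-y))$ and $k_v(x,y)-k(e^v(x-y))$ have size $\rho$ at scale $v$ on $B(x_0,10\rho)^2$.
\item[(P3)] (Green function). The kernel $\int_0^\infty e^{(d-s)v}k_v\dd v$ is that of $\Theta(\sqrt{-\Delta})$, where $\Theta>0$ and $\Theta(\omega)-a_s\omega^{-s}$ decreases rapidly as $\omega\to\infty$.
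\item[(P4)] (Chaos). We have $\nu_{\beta,t}=e^{\beta X_t-\beta^2t/2+O(e^{-t})}\vol$. One can realize $X$ so that
\[
\mu_\beta=e^{\beta(U+\xi)+\beta^2g_0/2}\,\nu_\beta,
\]
where $U$ is a smooth field independent of $\F_\infty$ and $\xi$ is a random constant.
\end{enumerate}
\end{proposition}

\step{Verification of (P0)--(P2).}
The operator $F(e^{-v}\sqrt{-\Delta})$ is a superposition of the operators $\cos(t\sqrt{-\Delta})$ with $|t|\le e^{-v}/2$. So (P1) follows from finite speed of propagation.

Write $F(\omega)=f(\omega^2)$ with $f$ a Schwartz function. By \cite[Theorem~14.9]{Zwo12}, $f(-\hbar^2\Delta)$ is a semiclassical pseudodifferential operator of order $-\infty$ with principal symbol $f(|\xi|_x^2)$. Take $\hbar=e^{-v}$, and let $A_x$ be the square root of the metric tensor in a chart. Fourier inversion shows that $\chi_v(x,y)-\chi(e^vA_x(x-y))$ has size $e^{-v}$ at scale $v$. The same holds for $k_v$. This gives (P0). It also gives (P2), because $A_x=\mathrm{Id}+O(\rho)$ on $B(x_0,10\rho)$ and the derivatives of $A_x$ are bounded.

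\step{Verification of (P3).}
We have $\Theta(\omega)=\int_0^1\rho^{s-1}F(\rho\omega)^2\dd\rho$, and the same integral over $(0,\infty)$ equals $a_s\omega^{-s}$.

\step{Verification of (P4).}
By (P1) and (P2), $k_v(x,y)=k(e^v\dist(x,y))+O(e^{-v})$. Hence $\Var X_t(x)=t+\varpi(x)+O(e^{-t})$ with $\varpi$ continuous. Also, the covariance of $X_\infty$ is $-\log\dist$ plus a continuous function, equal to $g_0+\varpi$ on the diagonal. So $\nu_\beta$ is $e^{\beta^2\varpi/2}$ times the usual chaos of $X_\infty$, which proves the first claim.

For $j\ge1$, the variables $\int_\R\int_M e^{-dv/2}F(e^{-v}\omega_j)\varphi_j\dd W$ are independent with variances $a_d\omega_j^{-d}$. We take them as the coefficients of $X$. The contributions of $v<0$ have rapidly decreasing variances and define $U$. Then $X=X_\infty+U+\xi$, where $-\xi$ is the spatial mean of $X_\infty$. Adding $U+\xi$ changes the covariance by a smooth function. The resulting change in the Wick normalization is cancelled by the factor $e^{\beta^2g(x,x)/2}$ in the definition of $\mu_\beta$. \qed

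\begin{lemma}\label{lem:chaos}
On $M$ and on $\R^d$ the following hold for $0<\beta<\sqrt{2d}$.
\begin{enumerate}
\item For $0<p<2d/\beta^2$, $r\ge0$ and $\rho\lesssim1$,
\[
\E\big[\big(e^{dr}\nu^{(r)}_\beta(B(x,\rho e^{-r}))\big)^p\big]\lesssim\rho^{(d+\beta^2/2)p-\beta^2p^2/2}.
\]
\item Uniformly over Borel sets $S$,
\[
\E\Big[\sup\Big\{\Big|\int_Sf\dd(\nu_\beta-\nu_{\beta,t})\Big|:\ \|f\|_\infty+\operatorname{Lip}(f)\le1\Big\}\Big]\lesssim e^{-ct}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The covariance of $X_\infty-X_r$ is $\log_+(e^{-r}/\dist)+O(1)$. By Kahane's convexity inequality, (1) is therefore the standard moment estimate for GMC \cite[Section~2]{RV14}.

For (2), take $1<\alpha<\min(2,2d/\beta^2)$. Given $\F_t$, the variables $(\nu_\beta-\nu_{\beta,t})(S\cap I_z)$, $z\in\mathcal N_t$, are centered. By (P1) they form $O(1)$ independent families. So \eqref{eq:vbe} and (1) give
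\[
\E[|(\nu_\beta-\nu_{\beta,t})(S)|^\alpha]\lesssim e^{-(\alpha-1)(d-\alpha\beta^2/2)t}.
\]
Now cut $S$ into $O(e^{c'dt})$ pieces of diameter $e^{-c't}$, with $c'$ small. Replace $f$ by a constant on each piece and apply the last bound to each piece.
\end{proof}

\section{Eigenvalue asymptotics for Gaussian multiplicative chaos}\label{sec:weyl}

In this section $s>s_\gamma$. Put $p_*=\sqrt{2d}/\gamma$. Then $1<p_*<2d/\gamma^2$, and $\tau<0$ on $(\theta,p_*]$. We fix $q$, $p_0$ and $\alpha\in(1,2)$ with
\[
0<q<\theta<p_0<\alpha p_0<p_*,\qquad\tau(q)<1,
\]
and we set $b=-\tau'(\theta)=s+\gamma^2/2-\theta\gamma^2>0$.

For a finite measure $\nu$ and integers $j,r\ge0$, let $T_j[\nu]$ be the non-negative operator on $L^2(\nu)$ with kernel $\int_j^{j+1}e^{(d-s)v}k_v\dd v$, and let
\[
T^r[\nu]=\sum_{j\ge r}T_j[\nu].
\]
For our measures this series converges in norm, by Lemma~\ref{lem:schatten} below. A bar marks Euclidean objects, as in $\bar T^r$ and $\bar\nu_\gamma$. For $A\subset\R^d$ we write $T_A=\bar T^0[\bar\nu_\gamma|_A]$. Dilation by $e^r$ shows that
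\begin{equation}\label{eq:scaling}
\text{the spectra of }\ \bar T^r[\bar\nu^{(r)}_\gamma|_A]\ \text{ and }\ e^{-sr}T_{e^rA}\ \text{ have the same law.}
\end{equation}

The two main estimates are as follows.

\begin{proposition}\label{prop:mean}
There are $c_*,\delta_0>0$ such that, uniformly over Euclidean cells $A$ and $u\ge0$,
\[
m(u;A):=\E[n(u;T_A)]=c_*|A|e^{\theta u}+O(e^{(\theta-\delta_0)u}).
\]
\end{proposition}

\begin{proposition}\label{prop:lln}
There is $\delta>0$ such that, for every deterministic Lipschitz function $V$ on $M$ and all $u\ge0$,
\[
\PP\Big(\Big|e^{-\theta u}n(u;T^0[e^V\nu_\gamma])-c_*\int_Me^{\theta V}\dd\nu_{\theta\gamma}\Big|>e^{-\delta u}\Big)\lesssim e^{-\delta u}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Let $\nu=e^V\nu_\gamma$ with $V$ Lipschitz. Apply Proposition~\ref{prop:lln} at $\lceil e^{\delta i/2}\rceil$ equally spaced points of each interval $[i,i+1]$. By the Borel--Cantelli lemma and monotonicity in $u$, almost surely
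\[
e^{-\theta u}n(u;T^0[\nu])=c_*\int e^{\theta V}\dd\nu_{\theta\gamma}+O(e^{-\delta u/2}).
\]

Equip $H^{s/2}(M)$ with the norm $\|f\|_\Theta^2=\sum_j|\langle f,\varphi_j\rangle|^2/\Theta(\omega_j)$. By (P3), $\langle T^0[\nu]h,h\rangle$ is the squared dual norm of $h\nu$. So restriction of smooth functions extends to a compact map $J:H^{s/2}\to L^2(\nu)$ with $JJ^*=T^0[\nu]$. Therefore $n(u;T^0[\nu])$ is the largest dimension of a space of smooth functions on which $\|f\|_\Theta^2<e^u\int|f|^2\dd\nu$.

Let $\Omega=\lambda^{\theta/(2d)}$. The functions orthogonal to all $\varphi_j$ with $\omega_j\le\Omega$ form a space of codimension $O(\Omega^d)$. On it, $a_s\|f\|_\Theta^2=(1+O(\Omega^{-1}))\|(-\Delta)^{s/4}f\|^2$. Hence
\[
N(\lambda;\nu)\lessgtr n\big(\log(\lambda/a_s)\pm C\Omega^{-1};T^0[\nu]\big)\pm C\lambda^{\theta/2}.
\]

Now condition on $U$ and replace $V$ by $V+\gamma U$. A constant factor in the measure only rescales $\lambda$. So (P4) gives \eqref{eq:weighted}, with a power-saving error, for each Lipschitz $V$, where
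\begin{equation}\label{eq:c}
\mathbf c=c_*\,a_s^{-\theta}\,e^{-\theta(\theta-1)\gamma^2g_0/2}.
\end{equation}
This constant is defined on $\R^d$ and does not depend on $M$. Finally, $N(\lambda;e^V\mu_\gamma)$ is monotone in $V$, so \eqref{eq:weighted} extends from a countable dense family to all of $C(M)$.
\end{proof}

\subsection{Singular value estimates}

For $z\in\mathcal N_j$ put $w_z=e^{(d-s)j}\nu(B(z,2e^{-j}))$.

\begin{lemma}\label{lem:block}
Let $\nu$ be a finite measure and $S$ a Borel set. Let $H$ vanish for $\dist(x,y)>e^{-j}$, and have size $he^{(d-s)j}$ at scale $j$ on $B(z,3e^{-j})^2$ whenever $I_z$ meets $S$. Then, for every $p>0$, the operator on $L^2(\nu)$ with kernel $\one_S(x)H(x,y)$ satisfies
\[
\|\one_SH\|_p^p\lesssim h^p\sum_{z\in\mathcal N_j:\ I_z\cap S\ne\emptyset}w_z^p .
\]
\end{lemma}

\begin{proof}
The operator is the sum of the blocks $\one_{S\cap I_z}H\one_{B(z,2e^{-j})}$. In one block, multiply $H$ by a smooth cutoff and expand it in a Fourier series in $(x,y)$ with period of order $e^{-j}$. (For the finitely many $j$ for which the balls do not fit in a chart, first use a partition of unity.) The block becomes a sum of rank-one operators, indexed by $\boldsymbol n\in\Z^{2d}$, with norms $O(hw_z(1+|\boldsymbol n|)^{-L})$ for every $L$. So its $\mathcal S_p$ norm is $O(hw_z)$. The blocks form $O(1)$ families in which the balls are disjoint, and each family is an orthogonal sum.
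\end{proof}

\begin{lemma}\label{lem:schatten}
Let $\nu$ be $e^V\nu_\gamma$ on $M$, or $\bar\nu_\gamma|_A$ for a Euclidean cell $A$.
\begin{enumerate}
\item For $\theta<p\le p_*$ we have $\E[\|T^r[\nu]\|_p^p]\lesssim e^{-cr}$.
\item For every partition of $M$, or of $A$, into $L$ cells $Q$,
\[
\E\Big[\Big\|T^0[\nu]-\bigoplus_QT^r[\nu|_Q]\Big\|_q^q\Big]\lesssim L^{q+1}e^r .
\]
\item For $\theta<p\le p_0$ and all $u\in\R$, we have $\E[n(u;T_A)^\alpha]^{1/\alpha}\lesssim e^{pu}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:chaos}(1),
\begin{equation}\label{eq:w}
\E[w_z^p]\lesssim e^{(\tau(p)-d)j}\qquad(z\in\mathcal N_j,\ 0<p\le p_*).
\end{equation}
Lemma~\ref{lem:block} then gives $\E[\|T_j\|_p^p]\lesssim e^{\tau(p)j}$, and (1) follows from \eqref{eq:triangle}.

The operator in (2) equals $\sum_{j<r}T_j+\sum_Q\one_QT^r\one_{Q^c}$. The first sum has mean $q$-th power $O(e^r)$, since $\tau(q)<1$. In $\one_QT_j\one_{Q^c}$ only points within $e^{-j}$ of $\partial Q$ matter. So Lemma~\ref{lem:block} gives
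\[
\E[\|\one_QT_j\one_{Q^c}\|_q^q]\lesssim e^{(\tau(q)-1)j},
\]
which decays geometrically. Now apply \eqref{eq:triangle}.

For (3) we work on $\R^d$, in a fixed ball $B_0$ containing all the balls involved. Let $O_j=e^{-j}\sup_{B_0}|\nabla X_j|$. For $x\in B(z,e^{-j}/2)$,
\[
w_z\le e^{\gamma X_j(x)-(s+\gamma^2/2)j+3\gamma O_j}\,\zeta_z,\qquad\zeta_z=e^{dj}\bar\nu_\gamma^{(j)}(B(z,2e^{-j})).
\]
The $\zeta_z$ are independent of $\F_j$ and bounded in $L^{\alpha p}(\PP)$. Average the $p$-th power of this inequality over $x$, and apply Minkowski's inequality conditionally on $\F_j$. This gives
\[
\Big\|\sum_{z\in\mathcal N_j}w_z^p\Big\|_{L^\alpha(\PP)}\lesssim e^{\tau(p)j}\,\big\|e^{CO_j}\bar\nu_{p\gamma,j}(B_0)\big\|_{L^\alpha(\PP)}\lesssim e^{\tau(p)j+C\sqrt j}.
\]
The last step uses H\"older's inequality, \eqref{eq:gauss} for $O_j$, and Lemma~\ref{lem:chaos}(1), which applies because $\alpha<2d/(p\gamma)^2$. By Lemma~\ref{lem:block} and \eqref{eq:triangle}, $\|T_A\|_p^p$ is bounded in $L^\alpha(\PP)$. Finally, $n(u;T_A)\le e^{pu}\|T_A\|_p^p$.
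\end{proof}

To compare different measures on $\R^d$, we move the operators to the fixed space $\mathcal H=L^2((0,\infty)\times\R^d)$. Define $R^r:\mathcal H\to L^2(\nu)$ and $\mathcal B^r[\nu]$ by
\[
R^rh(x)=\int_r^\infty\!\!\int e^{(d-s/2)v}\chi(e^v(x-y))h(v,y)\dd y\dd v,\qquad\mathcal B^r[\nu]=(R^r)^*R^r .
\]
Since $R^r(R^r)^*=\bar T^r[\nu]$, the operators $\mathcal B^r[\nu]$ and $\bar T^r[\nu]$ have the same non-zero eigenvalues. The map $\nu\mapsto\mathcal B^r[\nu]$ is linear and monotone.

\begin{lemma}\label{lem:uv}
Let $Q$ be a cell. Let $\nu$ be either $e^V\nu_\gamma|_Q$ read in a normalized chart, or $\bar\nu_\gamma^{(r)}|_Q$. Put $\nu_t=\E[\nu\,|\,\F_t]$. Then, uniformly in $Q$ and $t\ge r$,
\[
\E\big[\|\mathcal B^r[\nu]-\mathcal B^r[\nu_t]\|\big]\lesssim e^{-ct}.
\]
\end{lemma}

\begin{proof}
In the second case, $(\nu,\nu_t)$ is the conditional expectation of $(\bar\nu_\gamma|_Q,\bar\nu_{\gamma,t}|_Q)$ given the noise after time $r$. By Jensen's inequality, in both cases the bound of Lemma~\ref{lem:chaos}(2) holds for $\nu-\nu_t$, and \eqref{eq:w} holds for $\nu$ and $\nu_t$ with $p=p_*>1$. As in Lemma~\ref{lem:schatten}(1), it follows that $\E[\|R^j\|^2]\lesssim e^{-cj}$ for either measure.

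Let $j\ge0$, and split $R^r=R'+R^{\max(j,r)}$. For either measure, replacing $R^r$ by $R'$ changes $\mathcal B^r$ by an operator of mean norm $O(e^{-cj})$. Also $\|R'h\|_{C^1}\lesssim e^{(d+1)j}\|h\|_{\mathcal H}$. Applying Lemma~\ref{lem:chaos}(2) to the functions $|R'h|^2$, we bound the expectation in the statement by $C(e^{-cj}+e^{2(d+1)j-ct})$. Take for $j$ the integer part of a small multiple of $t$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:mean}}

Write $m_\ell(v)=m(v;[0,\ell)^d)$, $m=m_1$ and $\Phi(v)=e^{-\theta v}m(v)$. Lemma~\ref{lem:schatten}(3) gives
\begin{equation}\label{eq:apriori}
\Phi(v)\le C_pe^{(p-\theta)v}\qquad(v\in\R,\ \theta<p\le p_0).
\end{equation}
Let $u$ be large, and put
\[
\eta=e^{-\varepsilon u},\qquad\ell=\eta^2,\qquad\mathcal R(v)=\eta^{-q}\ell^{-d(q+1)}e^{qv}.
\]
We fix $\varepsilon>0$ so small that $\mathcal R(u)\le e^{(\theta-\varepsilon)u}$.

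\step{Step 1. Approximate additivity.}
Cut $A$ by a grid of mesh $\ell$. The number of cubes contained in $A$ and the number meeting $A$ are both $\ell^{-d}(|A|+O(\ell))$. The function $m(v;\cdot)$ is monotone and translation invariant. So \eqref{eq:weylineq} and Lemma~\ref{lem:schatten}(2) with $r=0$ give, for all $v\in\R$,
\begin{equation}\label{eq:add}
m(v;A)\lessgtr(|A|\pm C\ell)\,\ell^{-d}m_\ell(v\pm\eta)\pm C\mathcal R(v).
\end{equation}
Taking for $A$ the unit cube and rearranging,
\begin{equation}\label{eq:add2}
\ell^{-d}m_\ell(v)\lessgtr(1\pm C\ell)\,m(v\pm\eta)\pm C\mathcal R(v).
\end{equation}
The same holds with mesh $e\ell$. By \eqref{eq:add} and \eqref{eq:add2}, it suffices to prove that $\Phi(u)$ converges exponentially fast to a positive limit.

\step{Step 2. The renewal equation.}
Let $Q=[0,\ell)^d$. Repeating Step~1 for the unit cube with $r=1$ gives
\[
m(u)\lessgtr(1\pm C\ell)\,\ell^{-d}\,\E\big[n(u\pm\eta;\bar T^1[\bar\nu_\gamma|_Q])\big]\pm C\mathcal R(u).
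\]
We have $\bar\nu_\gamma=e^{\gamma X_1-\gamma^2/2}\bar\nu^{(1)}_\gamma$. Let $Y=\gamma X_1(0)-\gamma^2/2-s$, and let $O$ be the oscillation of $\gamma X_1$ on $Q$. By monotonicity in the measure and \eqref{eq:scaling},
\[
\E\big[n(v;\bar T^1[\bar\nu_\gamma|_Q])\,\big|\,\F_1\big]\lessgtr m_{e\ell}(v+Y\pm O).
\]
By \eqref{eq:gauss}, $\PP(O>\eta)\lesssim e^{-c/\eta^2}$. So, by Lemma~\ref{lem:schatten}(3) and Cauchy--Schwarz, we may replace $O$ by $\eta$ at a total cost $O(\mathcal R(u))$. Then \eqref{eq:add2} yields
\[
m(u)\lessgtr(1\pm C\ell)\,e^d\,\E[m(u+Y\pm3\eta)]\pm C\mathcal R(u).
\]

Now $\E[e^{d+\theta Y}]=e^{\tau(\theta)}=1$. Under the probability with density $e^{d+\theta Y}$, the variable $-Y$ is Gaussian with mean $b$ and variance $\gamma^2$. Let $\mathfrak g$ be this Gaussian density. Then
\[
e^d\,\E[m(v+Y)]=e^{\theta v}(\mathfrak g*\Phi)(v).
\]
Apply \eqref{eq:apriori} with $p-\theta<\varepsilon/2$. It shows that $\mathfrak g*\Phi$ and its derivative are $O(e^{\varepsilon u/2})$ near $u$. Hence $\Psi=\Phi-\mathfrak g*\Phi$ satisfies $\Psi(u)=O(e^{-\varepsilon u/2})$. For the remaining values of $u$ we use \eqref{eq:apriori} with $p=p_0$, and obtain
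\[
|\Psi(u)|\lesssim e^{-c|u|}\qquad(u\in\R).
\]

\step{Step 3. Convergence.}
Write $\widetilde f(w)=\int_\R f(u)e^{-wu}\dd u$. The function $\widetilde\Psi$ is bounded and holomorphic in a strip around the imaginary axis, and $\widetilde{\mathfrak g}(w)=e^{-bw+\gamma^2w^2/2}$. If the strip is thin enough, the only zero of $1-\widetilde{\mathfrak g}$ in it is a simple zero at $0$. By \eqref{eq:apriori}, $\widetilde\Phi$ converges absolutely for small $\operatorname{Re}w>0$. So, for small $a>0$,
\[
(\mathfrak g*\Phi)(u)=\frac1{2\pi i}\int_{\operatorname{Re}w=a}\frac{\widetilde{\mathfrak g}(w)\widetilde\Psi(w)}{1-\widetilde{\mathfrak g}(w)}\,e^{wu}\dd w .
\]
The integrand has Gaussian decay, so we can move the contour to the left of $0$. This gives
\begin{equation}\label{eq:limit}
\Phi(u)=c_*+O(e^{-cu})\quad(u\ge0),\qquad c_*=\frac1b\int_\R\Psi(u)\dd u .
\end{equation}

\step{Step 4. Positivity of the limit.}
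For large $j$, place at least $ce^{dj}$ balls $B=B(x,c_1e^{-j})$ in the unit cube, at mutual distances larger than $e^{-j}$. Here $c_1$ is chosen so that $k\ge1/2$ on $B(0,2ec_1)$. The indicators of these balls are orthogonal for the form of $\bar T_j\le T_{[0,1)^d}$. Their Rayleigh quotients for this form are at least $ce^{(d-s)j}\bar\nu_\gamma(B)$.

Consider the event that $X_j(x)\ge\theta\gamma j$, that the oscillation of $X_j$ on $B$ is at most $j^{2/3}$, and that $e^{dj}\bar\nu_\gamma^{(j)}(B)\ge c$. The first condition has probability $e^{-\theta^2\gamma^2j/2+o(j)}$. The second fails with probability $O(e^{-cj^{4/3}})$. The third is independent of both and has a fixed positive probability. On this event the Rayleigh quotient is at least $e^{-bj-o(j)}$. Since $d-\theta^2\gamma^2/2=\theta b$, we get $m(u_j)\ge e^{\theta u_j-o(u_j)}$ along a sequence $u_j=bj+o(j)$. This contradicts \eqref{eq:limit} unless $c_*>0$. \qed

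\subsection{Proof of Proposition~\ref{prop:lln}}

Let $\nu=e^V\nu_\gamma$ and $\kappa=\min\{1,|\tau(\alpha\theta)|/(8d)\}$. For large $u$ put
\[
r=\lceil\varepsilon u\rceil,\qquad\rho=e^{-r},\qquad\ell=e^{-(1+\kappa)r},\qquad\eta=e^{-\kappa r/2},\qquad t=\Lambda u .
\]
We shall choose first $\varepsilon>0$ small, then $p\in(\theta,p_0]$ close to $\theta$, and $\Lambda$ large. Constants $C$ in expressions of the form $Cr$ do not depend on these choices or on $V$.

Cut each simplex by a grid of mesh $\ell$. This gives $O(\ell^{-d})$ cells $Q$. A ball of radius $\ell$ meets $O(1)$ of them, and a ball of radius $4\rho$ meets $O(e^{d\kappa r})$. Choose $x_Q\in Q$, and identify $Q$ with its image in a normalized chart at $x_Q$.

\step{Step 1. Decoupling the cells and flattening the Green function.}
Write
\[
T^0[\nu]=\bigoplus_Q\bar T^r[\nu|_Q]+E_1+E_2,\qquad E_2=\bigoplus_Q\sum_{j\ge2r}(T_j-\bar T_j)[\nu|_Q].
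\]
The term $E_1$ consists of the operator in Lemma~\ref{lem:schatten}(2) and the terms $(T_j-\bar T_j)[\nu|_Q]$ with $r\le j<2r$. By that lemma, Lemma~\ref{lem:block} and \eqref{eq:w}, we have $\E[\|E_1\|_q^q]\lesssim e^{Cr}$.

By (P2), Lemma~\ref{lem:block} applies to $(T_j-\bar T_j)[\nu|_Q]$ with $h=\rho$. For $j\ge2r$, each $I_z$ meets $O(1)$ cells. Therefore
\[
\E[\|E_2\|_p^p]\lesssim\rho^p\sum_j(1+j)^{2p}e^{\tau(p)j}\lesssim\rho^p .
\]
Since $\rho/\eta\le e^{-r/2}$, two applications of \eqref{eq:weylineq} give
\begin{equation}\label{eq:step1}
n(u;T^0[\nu])\lessgtr\sum_Qn(u\pm2\eta;\bar T^r[\nu|_Q])\pm\mathcal E,\qquad\E[\mathcal E]\lesssim e^{qu+Cr}+e^{pu-pr/2}.
\end{equation}

\step{Step 2. Freezing the coarse field and flattening the fine field.}
In the chart of $Q$ write $\vol=\jmath(y)\dd y$, so that $\jmath=1+O(\rho)$ on $B(x_Q,2\rho)$. On this ball, $W^Q(h)=W(\jmath^{-1/2}h)$ is a Euclidean white noise. For $x\in Q$ define
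\[
X^Q_t(x)=\int_r^t\!\!\int e^{dv/2}\chi(e^v(x-y))\,W^Q(\mathrm dv,\mathrm dy).
\]
Let $\nu^Q$ be the associated chaos on $Q$, and $\nu_t^Q$ its approximation at time $t$. Then $\nu^Q$ has the law of $\bar\nu_\gamma^{(r)}|_Q$. It depends only on the noise in $(r,\infty)\times B(x_Q,2\rho)$.

Consider the following events.
\begin{itemize}
\item[$\Omega_1$:] $\sup_M|X_r|\le Cr$, and $X_r$ oscillates by at most $\eta$ on every $Q$.
\item[$\Omega_2$:] $|X_t-X_r-X_t^Q|\le\eta$ on every $Q$.
\item[$\Omega_3$:] $\|\mathcal B^r[\nu|_Q]-\mathcal B^r[\nu_t|_Q]\|+\|\mathcal B^r[\nu^Q]-\mathcal B^r[\nu^Q_t]\|\le e^{-3u}$ for every $Q$.
\end{itemize}
Each has probability $1-O(e^{-r})$. For $\Omega_1$ this follows from \eqref{eq:gauss}, applied to $X_r$ and to $e^{-r}\nabla X_r$, because $\ell e^r=\eta^2$. For $\Omega_2$, property (P2) shows that the difference has variance $O(\rho^2t)$ and that its gradient has variance $O(\rho^2e^{2t})$. So \eqref{eq:gauss} applies again, because $\rho\le\eta^2$. For $\Omega_3$ it follows from Lemma~\ref{lem:uv} when $\Lambda$ is large.

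Put
\[
u_Q=u+V(x_Q)+\gamma X_r(x_Q)-(s+\gamma^2/2)r,\qquad n_Q(v)=n(v+sr;\bar T^r[\nu^Q]).
\]
On $\Omega_1$ we have $|u_Q-u|+sr\le Cr\le u/2$ if $\varepsilon$ is small. On $\Omega_1\cap\Omega_2$ we have, by (P4),
\[
\nu_t|_Q=e^{u_Q-u+sr+O(\eta)}\,\nu_t^Q .
\]
On $\Omega_3$ we can pass from $\nu|_Q$ to $\nu_t|_Q$, and from $\nu_t^Q$ to $\nu^Q$, by \eqref{eq:weylineq} without its last term. So on the intersection of the three events, \eqref{eq:step1} becomes
\begin{equation}\label{eq:step2}
n(u;T^0[\nu])\lessgtr\Sigma^\pm\pm\mathcal E,\qquad\Sigma^\pm=\sum_Qn_Q(u_Q\pm C\eta).
\end{equation}

\step{Step 3. The conditional mean.}
The event $\Omega_1$ and the levels $u_Q$ are $\F_r$-measurable. The functions $n_Q$ are independent of $\F_r$, and by \eqref{eq:scaling} each has the law of $n(\cdot\,;T_{e^rQ})$. The equation $\tau(\theta)=0$ gives
\[
e^{dr}e^{\theta u_Q}=e^{\theta u}\,e^{\theta V(x_Q)}\,e^{\theta\gamma X_r(x_Q)-\theta^2\gamma^2r/2}.
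\]
By Proposition~\ref{prop:mean} and (P4), on $\Omega_1$ we therefore have
\begin{equation}\label{eq:step3}
\E[\Sigma^\pm\,|\,\F_r]=c_*(1+O(\eta))\,e^{\theta u}\int_Me^{\theta V}\dd\nu_{\theta\gamma,r}+O(e^{(\theta-\delta_0)u+Cr}).
\end{equation}
By Lemma~\ref{lem:chaos}(2), the integral differs from $\int e^{\theta V}\dd\nu_{\theta\gamma}$ by $O(e^{-cr})$ in $L^1(\PP)$.

\step{Step 4. Concentration and conclusion.}
Given $\F_r$, the terms of $\Sigma^\pm$ form $O(e^{d\kappa r})$ independent families. On $\Omega_1$, Lemma~\ref{lem:schatten}(3) bounds their conditional $\alpha$-th moments by a constant times
\[
e^{\alpha pu_Q}\le e^{2\alpha(p-\theta)u}e^{\alpha\theta u_Q}.
\]
Also $\E[e^{\alpha\theta u_Q}]\lesssim e^{\alpha\theta u+(\tau(\alpha\theta)-d)r}$, and there are $O(e^{d(1+\kappa)r})$ cells. So \eqref{eq:vbe} gives
\begin{equation}\label{eq:step4}
\E\big[\one_{\Omega_1}\big|\Sigma^\pm-\E[\Sigma^\pm\,|\,\F_r]\big|^\alpha\big]\lesssim e^{\alpha\theta u}\exp\big((\tau(\alpha\theta)+\alpha d\kappa)r+2\alpha(p-\theta)u\big).
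\end{equation}
By the choice of $\kappa$, we have $\tau(\alpha\theta)+\alpha d\kappa<0$.

Choose $\varepsilon$ so that $C\varepsilon<\min\{\theta-q,\delta_0,1/2\}$. Then choose $p$ so close to $\theta$ that $p-\theta<\theta\varepsilon/4$ and that the last factor in \eqref{eq:step4} is $O(e^{-cu})$. All the errors in \eqref{eq:step1}--\eqref{eq:step4} are now $O(e^{(\theta-c)u})$ in $L^1(\PP)$, with $c$ independent of $V$. Markov's inequality completes the proof. \qed

\section{Explicit constants, eigenfunctions and the range $s<s_\gamma$}\label{sec:rest}

\subsection{Proof of Theorem~\ref{thm:const}}

Fix $\gamma$, and let $s_0>s_\gamma$ be such that $\theta_0=\theta(s_0)\in\{1,2\}$. We let $s$ decrease to $s_0$ and display the dependence on $s$. Differentiating $\tau(\theta(s))=0$ gives
\[
\theta_0-\theta(s)\sim\theta_0(s-s_0)/b,\qquad b=b(s_0).
\]

The error term in \eqref{eq:limit} comes from Lemma~\ref{lem:schatten} with three fixed exponents $q<\theta_0<p\le p_0$. It is therefore uniform for $s$ in a small interval $[s_0,s_1]$. Write $T(s)=T_{[0,1)^d}$. As $s\downarrow s_0$, the operators $T(s)$ increase to $T(s_0)$. By the min-max principle and monotone convergence, $m(u)$ converges for every $u$. The uniformity of \eqref{eq:limit} then gives $c_*(s)\to c_*(s_0)$, and
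\begin{equation}\label{eq:pole}
\E[\Tr T(s)^{\theta_0}]=\theta_0\int_\R m(u)e^{-\theta_0u}\dd u=\frac{\theta_0\,c_*(s)}{\theta_0-\theta(s)}+O(1)\sim\frac{b\,c_*(s_0)}{s-s_0}.
\end{equation}
The range $u<0$ contributes $O(1)$ by \eqref{eq:apriori}. We now compute the left side from the kernel $G(x)=\int_0^\infty e^{(d-s)v}k(e^vx)\dd v$ of $T(s)$.

If $\theta_0=1$, then $s_0=d$ and $b=d-\gamma^2/2$. For $s>d$ we have $\E[\Tr T(s)]=G(0)=1/(s-d)$. So $c_*=1/b$, and \eqref{eq:c} gives $\mathbf c=1/(a_db)$.

If $\theta_0=2$, then $s_0=(d+\gamma^2)/2<d$ and $b=d/2-\gamma^2$. The integral defining $G$, extended over all $v\in\R$, is $a_s$ times the Riesz kernel $R_{d,s}|x|^{s-d}$. So $G(x)=a_sR_{d,s}|x|^{s-d}+O(1)$, and
\[
\E[\Tr T(s)^2]=\iint_{[0,1)^{2d}}G(x-y)^2e^{\gamma^2K(x-y)}\dd x\dd y\sim\frac{\sigma_d\,a_{s_0}^2R_{d,s_0}^2\,e^{\gamma^2g_0}}{2(s-s_0)}.
\]
By \eqref{eq:pole} and \eqref{eq:c}, $\mathbf c=\sigma_dR_{d,s_0}^2/(2b)$. \qed

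\subsection{Proof of Corollary~\ref{cor:eigenfunctions}}

We work on the event where \eqref{eq:weighted} holds. Fix a real $\psi\in C(M)$ and $t\in\R$, and let $\lambda_n(t)$ be the eigenvalues for $e^{t\psi}\mu_\gamma$. Integrating \eqref{eq:weighted} against $\mathrm d\lambda/\lambda$ gives
\[
S_\lambda(t):=\sum_{n\ge1}\log_+\frac\lambda{\lambda_n(t)}\sim\frac{\mathbf c\,\lambda^\theta}{\theta}\int e^{\theta t\psi}\dd\mu_{\theta\gamma}.
\]
Let $L=N(\lambda;\mu_\gamma)-1$. Let $\varsigma_1\le\dots\le\varsigma_L$ be the Ritz values of the problem for $e^{t\psi}\mu_\gamma$ on the span of $f_1,\dots,f_L$. Then $\varsigma_n\ge\lambda_{n-1}(t)$, $\varsigma_1\ge e^{-|t|\|\psi\|_\infty}\lambda_1$, and
\[
\sum_{n=1}^L\log\frac{\lambda_n}{\varsigma_n}=\log\det\Big(\int e^{t\psi}f_i\bar f_j\dd\mu_\gamma\Big)_{i,j=1}^L\ge t\sum_{n=1}^L\int\psi|f_n|^2\dd\mu_\gamma .
\]
For the inequality, diagonalize the matrix by a unitary change of basis and apply Jensen's inequality to each diagonal entry. It follows that
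\[
t\sum_{\lambda_n<\lambda}\int\psi|f_n|^2\dd\mu_\gamma\le S_\lambda(t)-S_\lambda(0)+O(\log\lambda).
\]
Divide by $|t|\lambda^\theta$, let $\lambda\to\infty$, and then let $t\to0$ from each side. We obtain
\[
\lambda^{-\theta}\sum_{\lambda_n<\lambda}\int\psi|f_n|^2\dd\mu_\gamma\longrightarrow\mathbf c\int\psi\dd\mu_{\theta\gamma},
\]
which proves the corollary. \qed

\subsection{Proof of Theorem~\ref{thm:main}(2)}

By (P4) it suffices to treat $\nu_\gamma$. Since $s<s_\gamma$, there are $\beta'<\beta<\sqrt{2d}$ with $a:=\beta'\gamma-s-\gamma^2/2>0$. Let $A_j=\{x\in M:X_j(x)>\beta'j\}$.

By the Cameron--Martin formula, $\E[\nu_{\beta,j}(M\setminus A_j)]\to0$, whereas $\nu_{\beta,j}(M)\to\nu_\beta(M)>0$ almost surely. By Lemma~\ref{lem:chaos}(1) with $p$ slightly larger than $1$, the largest $\nu_{\beta,j}$-mass of a ball of radius $10e^{-j}$ tends to $0$ in probability. So $A_j$ contains an $\F_j$-measurable $10e^{-j}$-separated set whose cardinality tends to infinity in probability.

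Let $B_i$ be the balls of radius $e^{-j}$ centered at its points. Given $\F_j$, the variables $e^{dj}\nu_\gamma^{(j)}(B_i)$ are independent. By Lemma~\ref{lem:chaos}(1) and the Paley--Zygmund inequality, each exceeds $c$ with probability at least $c$. By \eqref{eq:gauss}, $X_j$ oscillates by at most $j^{2/3}$ on all these balls with probability tending to $1$. Hence, for each fixed $L$, with probability tending to $1$ at least $L$ of the balls satisfy
\[
\nu_\gamma(B_i)\ge e^{(s-d+a/2)j}.
\]

For each of these $L$ balls take a rescaled smooth bump function $h_i$, equal to $1$ on $B_i$ and supported in the doubled ball. Interpolation between integer Sobolev norms gives $\|(-\Delta)^{s/4}h_i\|^2\lesssim e^{(s-d)j}$. The supports are disjoint, so on the span of the $h_i$ we have
\[
\|(-\Delta)^{s/4}f\|^2\lesssim Le^{-aj/2}\int|f|^2\dd\nu_\gamma .
\]
Letting $j\to\infty$ shows that $N(\lambda;\nu_\gamma)\ge L$ almost surely, for every $L$ and every $\lambda>0$. \qed

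\end{document}
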